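\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\D{\Delta}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\l{\lambda}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\proofend}{\hspace*{\fill}\mbox{$\Box$}}
\newcommand{\claimstart}{\noindent{\bf Proof of Claim: }}
\newcommand{\claimend}{\par\noindent{\bf End of proof of Claim}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\title{On the worst-case number of moves in cuckoo hashing\\ and dynamic graph orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An insertion into a cuckoo hash table is known to move $O(1)$ items in expectation. We study the most expensive update, and show that w.h.p.\ no update need move more than $O(\log\log n)$ items. For insertions we prove this with $d\geq3$ random hash functions at every load below the threshold. It also holds for arbitrary hash functions of polylogarithmic maximum degree, if each bucket has two slots more than an off-line placement needs. For arbitrary sequences of insertions and deletions, fixed in advance, we show that a graph of arboricity $\a$ can be kept oriented with out-degree $O(\a)$ using, w.h.p., $O(\log\log n)$ reversals in every update. This improves the $O(\log n)$ bound of Brodal and Fagerberg from 1999.
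\end{abstract}

\section{Introduction}
In Cuckoo Hashing (Pagh and Rodler \cite{PR}, Fotakis, Pagh, Sanders and Spirakis \cite{FPSS}) every item is kept in one of $d$ buckets given by its hash values. A look-up therefore takes constant time in the worst case. The price is paid on insertion, when other items may have to be moved to make room. We ask how small the number of moves can be made for \emph{all} updates simultaneously.

The model is as follows. There is a set $L=\set{v_1,\ldots,v_n}$ of items and a set $R$ of $m$ buckets. Item $v$ has a non-empty set $N(v)\subseteq R$ of at most $d$ permitted buckets, and these sets define a bipartite graph $\G$. We call $\G$ \emph{random} if each $N(v)$ consists of $d$ independent uniform choices from $R$. A \emph{placement of capacity $b$} puts each item in a permitted bucket, with at most $b$ items per bucket. Item $v_k$ arrives in round $k$, and the round must end with a placement of $v_1,\ldots,v_k$. The \emph{cost} of a round is the number of items it moves.

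For random $\G$ and $b=1$ there is a sharp threshold $c_d^*$ for the load $n/m$ below which a placement exists w.h.p.\ \cite{DGMMPR,FP,FM}. The average cost is now well understood. Frieze and Johansson \cite{FJ} proved that random walk insertion has expected cost $O(1)$ when $d$ is large in terms of the load. After work of Walzer \cite{W}, Bell and Frieze \cite{BeF} extended this to all $d\geq3$ and all loads below $c_d^*$.

Less is known about the most expensive round. For the random walk it is polylogarithmic \cite{FMM,FPS}, and shortest augmenting paths give $O(\log n)$. Panigrahy \cite{P} obtained $O(\log\log n)$ for $d=b=2$, at loads some way below the threshold. Worst-case bounds independent of $n$ are known for modified schemes, such as those of Arbitman, Naor and Segev \cite{ANS}, where items may wait in a queue, and of Krapivin and Kuszmaul \cite{KK}. We keep the original scheme, with no queue or stash.

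Our insertion algorithm gives each bucket $y$ a number $\b$ of \emph{ordinary} slots and a label $\ell(y)$, initially $0$. For an item $x$ let $\ell(x)=\min_{y\in N(x)}\ell(y)$. The algorithm follows decreasing labels for at most $F$ steps. It then makes a \emph{test}, a random trial which occasionally produces room for one more item. The tests are defined in Section \ref{sec:detail}. The round for item $v$ runs as follows.

\medskip\noindent{\bf Algorithm} {\sc insert:}
\begin{enumerate}[{\bf Step} \bf 1]
\item $i\gets0$; $x_0\gets v$.
\item Let $y_i$ be a member of $N(x_i)$ of least label. {\bf If} $y_i$ has a free ordinary slot {\bf then goto} Step 6.
\item {\bf If} $i<F$ and an item $z$ in an ordinary slot of $y_i$ has $\ell(z)<\ell(y_i)$ {\bf then} $x_{i+1}\gets z$; $i\gets i+1$; {\bf goto} Step 2.
\item {\bf If} $i=F$ {\bf then} test $y_i$, and if the test succeeds {\bf goto} Step 6.
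\item $\ell(y_i)\gets\ell(y_i)+1$; $i\gets\max\set{i-1,0}$; {\bf goto} Step 2.
\item Move $x_j$ to $y_j$ for $j=0,1,\ldots,i$.
\end{enumerate}

Labels of this kind were brought to Cuckoo Hashing by Khosla, see \cite{KA}, to obtain linear total time. Ending a walk of length $O(\log\log n)$ in a rarely used spare slot is an idea of Bender, Kopelowitz, Kuszmaul, Porat and Stein \cite{BKKPS}, who analysed it on forests.

\begin{theorem}\label{th1}
Fix $d\geq3$ and $\gamma<c_d^*$, and let $\G$ be random with $n=\lfloor\gamma m\rfloor$. There is a randomized on-line algorithm that w.h.p.\ places all items with capacity one, in total time $O(n)$, so that every round has cost $O(\log\log n)$.
\end{theorem}

When $\G$ is arbitrary we have the \emph{on-line bipartite matching problem}, which has mostly been studied in the amortized sense; see Gupta, Kumar and Stein \cite{GKS} and Bernstein, Holm and Rotenberg \cite{BHR}. Worst-case bounds here turn the mere existence of a placement, which is all that is known for many explicit hash families, into a guarantee for every insertion. This is done in \cite{BKKPS} when $d=2$ and a placement of capacity one exists, which confines the load to below $1/2$. That paper asks for a version with larger buckets or more hash functions and a load close to one. Our second theorem provides one, since it loses only a factor $b/(b+2)$ in the load.

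\begin{theorem}\label{th2}
Fix $d,b,c\geq1$ and let $n$ be large. Let $\G$ be any graph that has a placement of capacity $b$ and in which each bucket has at most $D$ neighbors. There is a randomized on-line algorithm that, given $n$ and $D$, with probability at least $1-n^{-c}$ places all items with capacity $b+2$, in total time $O(n)$, so that every round has cost $O(\log D+\log\log n)$.
\end{theorem}

Remark \ref{rem:del} adds deletions, provided the items seen in a long run of updates can all be placed together. Deletions are much harder to handle if we only know that the items present at each \emph{single} time can be placed. For $d=2$ we regard buckets as vertices and items as edges, each directed out of the bucket that holds it. This gives the \emph{dynamic orientation problem} of Brodal and Fagerberg \cite{BF}. Edges are inserted and deleted, the arboricity stays at most $\a$, and all out-degrees must be kept $O(\a)$ by reversing edges.

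It was shown in \cite{BF} that $O(\log n)$ reversals per update suffice. The amortized bound has very recently been lowered \cite{HW,LL,IL}. For the worst case with constant out-degree we know of no improvement on $O(\log n)$, except for forests without deletions \cite{BKKPS}; see \cite{KKPS,BB,MNS} for other worst-case results. Our last theorem gives an exponential improvement, with no assumption on the degrees.

\begin{theorem}\label{th3}
Fix $c\geq1$. Consider a sequence of at most $n^c$ edge insertions and deletions, fixed in advance, in an initially empty simple graph on $n$ vertices whose arboricity never exceeds $\a$. There is a randomized on-line algorithm that maintains an orientation with out-degrees $O(\a)$ and, with probability at least $1-n^{-c}$, reverses $O(\log\log n)$ edges in every update.
\end{theorem}

For constant $b$ this applies to any two-choice table whose contents always have a placement of capacity $b$. The underlying simple graph has arboricity at most $2b$, and the at most $2b$ items joining a given pair of buckets can be moved together. So constant capacity and $O(\log\log n)$ moves per update suffice.

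\section{Proof of Theorems \ref{th1} and \ref{th2}}
\subsection{Outline of the main ideas}
Let $n_h$ be the number of buckets in $N(L)$ with label at least $h$. If there were no depth limit, Hall's condition with a little slack would make $n_h$ decrease geometrically. A failed test spoils this argument, because it raises the label of a bucket that may still have a cheap way out.

However, a failed test at height $h$ is caused by a new item whose label is about $F$ higher. If the geometric decay holds above $h$, then the number of such items is smaller than $n_h$ by a factor $e^{\Omega(F)}$. We can therefore afford polylogarithmically many failed tests per item when $F$ is a large multiple of $\log\log n$, and the decay passes down to the next height. It follows that tests need only succeed rarely, and so the reserve that they draw on is not exhausted in any large region.

\subsection{Detailed proof}\label{sec:detail}
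We work with a fixed graph $\G$ in which each bucket has at most $D$ neighbors and, for a constant $0<\e\leq1$,
\begin{equation}\label{slack}
(1+\e)|S|\leq\b|N(S)|\qquad\text{for all }S\subseteq L.
\end{equation}
In particular, at all times and for all $h\geq0$,
\begin{equation}\label{items}
|\set{x\in L:\ell(x)\geq h}|\leq\frac{\b n_h}{1+\e}.
\end{equation}

Tests are organized by \emph{groups}, each with a constant number $k$ of \emph{members}. Every group independently draws a \emph{secret}, consisting of a uniformly random member and a uniformly random number in $\set{1,\ldots,M}$. Each test is addressed to a member. The $j$th test addressed to $z$ succeeds if and only if $(z,j)$ is the secret of its group. We use two schemes.
\begin{enumerate}[(A)]
\item Each bucket has one \emph{spare} slot and is the only member of its group. A test of $y$ is addressed to $y$. On success the arriving item takes the spare slot and never moves again.
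\item Here $\b=1$, and the groups are blocks of $k$ consecutive items. A test of $y$ is addressed to the item in $y$. On success that item is discarded and the arriving item takes its slot.
\end{enumerate}

\begin{lemma}\label{lem1}
Assume \eqref{slack} and fix $c\geq1$. In either scheme we can choose $M$, and $F=O(\log D+\log\log n)$, so that with probability at least $1-n^{-c}$ we have at all times
\begin{equation}\label{decay}
n_{h-1}\geq(1+\e/2)n_h\qquad\text{for all }h\geq1.
\end{equation}
\end{lemma}

We first deduce the two theorems. A round that ends has cost at most $F+1$. Since $n_0\leq dn$, \eqref{decay} shows that Step 5 is executed $\sum_{h\geq1}n_h=O(n)$ times in all, and so every round does end. The path kept by {\sc insert} always satisfies
\begin{equation}\label{path}
\ell(v)=\ell(y_0)>\ell(y_1)>\cdots>\ell(y_i).
\end{equation}
Each advance in Step 3 is either undone by Step 5 or belongs to the final path of its round. By \eqref{path} and \eqref{items}, at most $\sum_v\ell(v)\leq\b\sum_{h\geq1}n_h=O(n)$ advances are of the second kind. Thus the total time is $O(n)$.

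For Theorem \ref{th2} we use scheme (A) with $\b=b+1$. A placement of capacity $b$ gives $|S|\leq b|N(S)|$, which is \eqref{slack} with $\e=1/b$.

For Theorem \ref{th1} we need Theorem 2.2 of Fountoulakis, Panagiotou and Steger \cite{FPS}, in the form used in \cite{BeF}.

\begin{claim}\label{cl:fps}
Let $d\geq3$ and $\gamma'<c_d^*$. There is a constant $\e>0$ such that a random $\G$ with at most $\gamma'm$ items w.h.p.\ satisfies \eqref{slack} with $\b=1$.
\end{claim}

Choose a constant $k$ with $\gamma k/(k-1)<c_d^*$. We may assume that $k-1$ divides $n$. To each block of $k-1$ consecutive items we add a \emph{dummy} item, with its own random choices, at a uniformly random position. We run {\sc insert} on the enlarged sequence with scheme (B), the dummy being the secret member of its block. Only dummies are ever discarded, and each real arrival requires at most three rounds of {\sc insert}.

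Whatever the positions of the dummies, the enlarged sequence consists of independent random items. So the enlarged graph is random and is independent of the secrets. W.h.p.\ it satisfies \eqref{slack}, by Claim \ref{cl:fps}, and has no bucket of degree greater than $\log n$. We condition on such a graph and apply Lemma \ref{lem1}. This gives Theorem \ref{th1}.

\subsection{Proof of Lemma \ref{lem1}}
Let $\Theta=O(\log n)$ be the least integer with $(1+\e/2)^\Theta>dn$, and halt the algorithm as soon as a label reaches $\Theta$. It is enough to prove \eqref{decay} at all times up to and including the halt, because \eqref{decay} forces $n_\Theta=0$.

Say that a group \emph{covers} its own bucket in scheme (A), and the permitted buckets of its members in scheme (B). A group covers at most $dk$ buckets, and a bucket is covered by at most $D$ groups. Each failed test addressed to a given member raises the label of one of at most $d$ buckets. So before the halt a member receives at most $J=d\Theta+1$ tests. Put
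\[
\d=\frac{\e}{8dk},\qquad M=\left\lceil\frac{eDJ}{\d}(e^2dD)^{1/\d}\right\rceil,\qquad s=\lceil(c+3)\log n\rceil,\qquad W=kMs,
\]
and let $F$ be the least integer with
\begin{equation}\label{defF}
\b(W+s)\leq\frac{\e}{8}\left(1+\frac\e2\right)^{F-1}.
\end{equation}
Then $F=O(\log D+\log\log n)$.

Call a test \emph{live} if no earlier test in the same group has succeeded.

\begin{claim}\label{cl:live}
With probability at least $1-n^{-c-2}$, no round contains more than $W$ failed live tests.
\end{claim}
\claimstart
The algorithm depends on the secrets only through the outcomes of its tests. Given the earlier outcomes, the secret of a group with no success so far is uniform on the pairs not yet tried. Since $J\leq M$, a live test tries one of these pairs, and so it succeeds with conditional probability at least $1/(kM)$. A success ends the round. The claim therefore fails with probability at most $ne^{-W/(kM)}=ne^{-s}$.
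\claimend

Call a group \emph{active} if its secret number is at most $J$. Groups are active independently, with probability $p=J/M$. Let $Z$ be the set of buckets covered by active groups. Only an active group can have a success, so every test that is not live takes place at a bucket of $Z$. Let $H$ be the graph on $N(L)$ in which two buckets are adjacent if they lie in a common set $N(x)$. Its maximum degree is at most $dD$.

\begin{claim}\label{cl:sparse}
With probability at least $1-2dn^{-c-2}$, every connected set $U$ of $H$ with $|U|\geq s$ satisfies $|U\cap Z|\leq\e|U|/8$.
\end{claim}
\claimstart
There are at most $dn(edD)^t$ connected sets of size $t$. If such a set violates the bound, then at least $j=\lceil\d t\rceil$ of the at most $Dt$ groups covering its buckets are active. This has probability at most
\[
\binom{Dt}{j}p^j\leq\left(\frac{eDp}{\d}\right)^j\leq(e^2dD)^{-t}.
\]
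Summing over the sets and over $t\geq s$ gives at most $2dne^{-s}$.
\claimend

Assume the conclusions of both claims, and fix a time. Call an execution of Step 5 \emph{forced} if $i=F$. Let $Y_h$ be the set of buckets counted by $n_h$, and let $f_h$ be the number of buckets whose label was raised from $h-1$ to $h$ by a forced step.

\begin{claim}\label{cl:growth}
For all $h\geq1$ we have $n_{h-1}\geq(1+\e)(n_h-f_h)$.
\end{claim}
\claimstart
Let $y\in Y_h$ be a bucket whose raise to $h$ was not forced. Its ordinary slots were full at that moment, and full slots stay full. Let $z$ be an item now in one of them. If $z$ last arrived in $y$ after the raise, then $y$ had the least label in $N(z)$ on its arrival, and so $\ell(z)\geq h$. Otherwise $z$ was in $y$ at the raise, and $\ell(z)\geq h-1$ because Step 3 did not apply. Labels never decrease. So at least $\b(n_h-f_h)$ items have label at least $h-1$, and we apply \eqref{items}.
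\claimend

It remains to bound $f_h$. By \eqref{path}, a forced raise to $h$ occurs in the round of an item $v$ with $\ell(v)\geq h+F-1$. Call such items \emph{sources}. By \eqref{items} there are at most $\b n_{h+F-1}$ of them. By Claim \ref{cl:live}, at most $W\b n_{h+F-1}$ forced raises to $h$ follow a live test.

Every other forced raise to $h$ occurs at a bucket $y\in Z$. The path $y_0,\ldots,y_F=y$ lies in $Y_h$ from then on, so the component of $H[Y_h]$ containing $y$ also contains $N(v)$ for some source $v$. Components of this kind with fewer than $s$ buckets have at most $s\b n_{h+F-1}$ buckets in total. By Claim \ref{cl:sparse}, the larger components contain at most $\e n_h/8$ buckets of $Z$. A bucket is raised to $h$ only once, and hence
\begin{equation}\label{fh}
f_h\leq\frac\e8n_h+\b(W+s)n_{h+F-1}.
\end{equation}

We now prove \eqref{decay} by downward induction on $h$. It is trivial when $n_h=0$. If it holds for all larger indices, then $n_{h+F-1}\leq(1+\e/2)^{1-F}n_h$. So $f_h\leq\e n_h/4$ by \eqref{defF} and \eqref{fh}, and Claim \ref{cl:growth} gives
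\[
n_{h-1}\geq(1+\e)(1-\e/4)n_h\geq(1+\e/2)n_h.
\]
This proves the lemma, and with it Theorems \ref{th1} and \ref{th2}.
\proofend

\begin{remark}\label{rem:del}\rm
Theorem \ref{th2} allows deletions if we use capacity $b+3$. Suppose that a fixed update sequence is cut into epochs of $\Omega(n)$ updates, and that the items present at some time during an epoch number at most $n$ and together satisfy the hypothesis of the theorem. Give each bucket two spare slots, used in alternate epochs. A deleted item stays in the table as a marker, to be revived if it returns. When an epoch begins we remove the markers, reset the labels and draw new secrets. Each update then also re-inserts one item from the spare slots of the previous epoch, while any remain.

The proof of Lemma \ref{lem1} does not require the ordinary slots to start empty. At most $\b n_F=o(n)$ items enter spare slots during an epoch, so these slots are cleared in time. Thus the cost bound holds throughout each epoch with probability at least $1-n^{-c}$, given that the earlier epochs succeeded.
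\end{remark}

\begin{remark}\label{rem:lower}\rm
In the setting of Theorem \ref{th1}, an on-line algorithm that uses just one augmenting path per round has w.h.p.\ a round of cost $\Omega(\log\log n)$. (Our algorithm is not of this kind, because it also moves dummies.) Let the \emph{depth} of a bucket be the least number of moves that would empty it. Cut the arrivals into $r=\lfloor\frac12\log_d\log n\rfloor$ equal stages $0,\ldots,r-1$. Suppose that stage $i$ begins with $p_im$ components, each having at most $d^i$ buckets, one of which is marked and has depth at least $i$. We can take $p_0=1$.

Consider an item of stage $i$ that chooses $d$ different marked buckets, whose components meet no other item of the stage. Its augmenting path enters only one of these components. So the bucket it receives has depth at least $i+1$, and we mark it for the next stage. The expected number of such items is at least $mp_i^de^{-O(d^i)}/r$, and changing one item changes this number by $O(1)$. By McDiarmid's inequality we can take $\log(1/p_{i+1})\leq d\log(1/p_i)+O(d^i+\log r)$ for as long as $p_i=n^{-o(1)}$. Hence w.h.p.\ $\log(1/p_r)=O(rd^r)=o(\log n)$, and some item of the last stage has only buckets of depth at least $r-1$.
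\end{remark}

\section{Proof of Theorem \ref{th3}}
\subsection{Outline of the main ideas}
The argument above counts the sources by Hall's condition. With deletions this fails, as any number of items can pass through a small set of buckets. We replace heights by time scales.

We first split each edge into $K=\Theta(\log n)$ tokens and balance the tokens deterministically. The key step shows that an overload that could have been created by $O(w)$ updates is flattened within the next $w$ updates, at the price of raising the ceiling by a $1/K$ fraction. There are only $O(\log n)$ scales $w$, so the ceiling stays bounded.

Two kinds of step are needed. A \emph{long} step carries a token a distance $O(\log\log n)$, which is enough to escape the overloaded region unless it starts in a small core. \emph{Short} steps ensure that little time is spent in that core. They are analysed against an orientation of the core chosen with hindsight, for which an amortized bound suffices.

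Random rounding then gives an orientation whose reversals come in bursts of size $O(\log n)$. We follow it with a delay. Only $O(\log n)$ edges lag behind at any time, so any overflow that they cause can be removed along a path of length $O(\log\log n)$.

Several ingredients have earlier sources. Splitting edges into copies appears in Sawlani and Wang \cite{SW}. Short steps are close to the greedy algorithm of Berglin and Brodal \cite{BB}, and comparison with an off-line orientation goes back to \cite{BF}. Random offsets were used for cup games by Bender, Farach-Colton and Kuszmaul \cite{BFK}.

\subsection{Detailed proof}
We use the amortized bound of \cite{LL}, and only as a statement of existence.

\begin{claim}\label{cl:amort}
There is an absolute constant $C\in\mathbb{N}$ with the following property. Every sequence of $u$ updates to an initially empty graph on at most $n$ vertices, with arboricity at most $\a$ throughout, admits a sequence of orientations with out-degrees at most $C\a$ and at most $Cu\log\log n$ reversals in total.
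\end{claim}

We may assume that $n$ is large and that $\a\leq n$. Note that a vertex set $U$ spans at most $\a|U|$ edges at any one time. Put
\[
\D=4C\a,\qquad K=4\lceil\log_2n\rceil,\qquad F=\lceil\log_2K\rceil,
\]
and let $A$ be a large absolute constant.

Each edge has $K$ \emph{tokens}, each held by one of its ends. A new edge gives all its tokens to one end, and a deleted edge takes its tokens with it. The \emph{load} of a vertex is the number of tokens it holds. There is an \emph{arc} $u\to v$ when $u$ holds a token of the edge $uv$. A vertex of load greater than $\D K$ has more than $\D$ arcs leaving it.

After each update we repeat the following procedure for as long as some load exceeds $\D K$ and fewer than $AFK$ token passes have been made since the update.

\medskip\noindent{\bf Algorithm} {\sc spread:}
\begin{enumerate}[{\bf Step} \bf 1]
\item Choose a vertex $u$ of maximum load.
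\item {\bf If} the number of times that $u$ has now been chosen is a multiple of $8F$ {\bf then} make a \emph{long step}. Among the vertices reachable from $u$ by at most $F$ arcs, including $u$, choose $v$ of least load. Pass one token along each arc of a shortest path from $u$ to $v$.
\item {\bf Otherwise} make a \emph{short step}. Among the arcs $u\to v$ choose the one whose head was least recently used by a short step from $u$, preferring heads never used. Pass one token along it.
\end{enumerate}

From now on a \emph{step} means a long or a short step. Either kind transfers one unit of load from $u$ to its \emph{recipient} $v$. The algorithm is deterministic and makes at most $2AFK$ passes per update. Since $u$ always has more than $\D$ arcs to choose from,
\begin{equation}\label{distinct}
\text{any $\D$ consecutive short steps from a given vertex have distinct recipients.}
\end{equation}

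For an integer $\l$ let $X_\l=\sum_v\max\set{\mathrm{load}(v)-\l,0}$. A step does not increase $X_\l$ if $X_\l>0$, and it leaves $X_\l\leq1$ otherwise. Hence
\begin{equation}\label{drift}
\text{if $X_\l=0$ at some moment and $j$ insertions have been made since, then $X_\l\leq jK+1$.}
\end{equation}

\begin{lemma}\label{lem2}
Let $\l$ and $w\geq1$ be integers with $\D K\leq\l\leq2\D K$. Suppose that $X_\l\leq3wK$ just before a run of $w$ consecutive updates. Then at some moment during the run all loads are at most $\l+\D$.
\end{lemma}

We postpone the proof and derive Theorem \ref{th3} in three stages.

\begin{claim}\label{cl:load}
At the end of every update all loads are at most $3\D K$.
\end{claim}
\claimstart
Consider update $t$, and put empty updates in front of the sequence if necessary. Let $q=\lceil\log_2(\a n)\rceil$, so that $q+1\leq K$. For $0\leq j\leq q$ let $I_j$ be the run of $2^j$ updates numbered $t-2^{j+1}+1,\ldots,t-2^j$. For $-1\leq j\leq q$ let $\l_j=\D K+(q-j)\D\leq2\D K$.

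There are at most $\a nK$ tokens, so $X_{\l_q}\leq2^qK$ just before $I_q$. Suppose that $X_{\l_j}\leq3\cdot2^jK$ just before $I_j$. By Lemma \ref{lem2}, $X_{\l_{j-1}}=0$ at some moment of $I_j$. If $j\geq1$, then \eqref{drift} gives $X_{\l_{j-1}}\leq2^jK+1\leq3\cdot2^{j-1}K$ just before $I_{j-1}$. By induction all loads are at most $2\D K$ at some moment of update $t-1$. By \eqref{drift} they are at most $2\D K+2K+1\leq3\D K$ after update $t$.
\claimend

Next we define a \emph{target} orientation. On insertion each edge receives a counter, with an independent uniform initial value in $\set{0,\ldots,K/4-1}$. The counter increases by one whenever a token passes along the edge. The edge is \emph{reviewed} at the end of the update that inserts it, and at the end of each update in which its counter reaches a new multiple of $K/4$. At a review the target directs the edge out of an end that holds at least $K/2$ of its tokens. At the end of any update fewer than $K/4$ tokens have passed since the last review, so the tail still holds more than $K/4$. By Claim \ref{cl:load} the target has out-degrees at most $12\D$.

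Let $\rho=16AF$ and $B=\lceil9c\log n\rceil$.

\begin{claim}\label{cl:smooth}
With probability at least $1-n^{-c}$, for every $w$ the target reverses at most $\rho w+B$ edges in every run of $w$ updates.
\end{claim}
\claimstart
Fix a run. The token passes do not depend on the counters. If $a$ tokens pass along an edge during the run, then the number of new multiples that its counter reaches is $\lfloor4a/K\rfloor$ or $\lceil4a/K\rceil$, with mean $4a/K$. These variables are independent for different edges. Their sum bounds the number of reversals and has mean at most $8AFw=\rho w/2$. By the Chernoff bounds it exceeds $\rho w+B$ with probability at most $e^{-B/3}\leq n^{-3c}$. There are at most $n^{2c}$ runs.
\claimend

Finally we describe the orientation that is actually maintained. Let $b=12\D+1$ and $P=\lceil\log_2(\rho+2B)\rceil+1$. An edge is \emph{wrong} if its direction differs from the target. In each update we first bring the target up to date, and give a new edge its target direction. We then make $\rho+P$ corrections, stopping early if no wrong edge remains. If some vertex has out-degree $b+1$, a correction reverses a wrong edge leaving that vertex. Otherwise it reverses any wrong edge.

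Every vertex of out-degree at least $b$ has a wrong edge leaving it, so this is well defined. At most one vertex has out-degree $b+1$ at any moment, and none has more. If one remains after the corrections, we reverse a shortest directed path from it to a vertex of out-degree less than $b$. All out-degrees are then at most $b=O(\a)$.

To bound the length of this path, let $U_r$ be the set of vertices within directed distance $r$ of its start. If every vertex of $U_r$ has out-degree at least $b$, then $U_{r+1}$ spans at least $b|U_r|$ edges, and so $|U_{r+1}|\geq2|U_r|$. If there are $\omega$ wrong edges then at most $\omega$ vertices have out-degree at least $b$. So the path exists and has length at most $\log_2\omega+1$.

Assume the conclusion of Claim \ref{cl:smooth}. Let $\omega_t$ be the number of wrong edges after update $t$, and let $r_t\leq\rho+B$ be the number of edges that the target reverses in that update. We show by induction that $\omega_t\leq B$, starting from $\omega_0=0$. If $\omega_{t-1}\leq B$, then there are at most $\rho+2B$ wrong edges when the path is chosen, so its length is at most $P$. Therefore either $\omega_t=0$ or
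\[
\omega_t\leq\omega_{t-1}+r_t-(\rho+P)+P=\omega_{t-1}+r_t-\rho.
\]
Summing from the last time at which there was no wrong edge, and using Claim \ref{cl:smooth}, we get $\omega_t\leq B$. So every update reverses at most $\rho+2P=O(\log\log n)$ edges, as required.

\subsection{Proof of Lemma \ref{lem2}}
Suppose that some load exceeds $\l+\D$ at every moment of the run. Then {\sc spread} makes at least $AFKw$ passes during the run. We show that it makes only $O(FKw)$, where all implied constants are absolute and independent of $A$. This is a contradiction when $A$ is large.

Call a step \emph{useful} if its recipient has load less than $\l+\D$ beforehand. A useful step lowers $X_{\l+\D}$ by one, and other steps leave it unchanged. This quantity starts at most $3wK$, and insertions add at most $wK$. So
\begin{equation}\label{useful}
\text{there are at most $4wK$ useful steps.}
\end{equation}

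Let $S$ be the set of vertices that have load at least $\l+\D$ at some moment of the run. Every step starts in $S$. The part of a vertex's load that lies between $\l$ and $\l+\D$ grows only through insertions and useful steps, and for a vertex of $S$ it reaches $\D$. Hence
\begin{equation}\label{sizeS}
\D|S|\leq3wK+wK+4wK=8wK.
\end{equation}

\begin{claim}\label{cl:core}
There is a set $T$ with $\D|T|\leq12w$ such that every long step starting outside $T$ is useful.
\end{claim}
\claimstart
Let $G^*$ be the graph of all edges present at some time during the run. A set $U$ spans at most $\a|U|+w$ edges of $G^*$. Put $S_0=S$, and let $S_{i+1}$ consist of the vertices of $S_i$ with at least $\D$ neighbors in $G^*[S_i]$. Then
\[
\D|S_{i+1}|\leq2\a|S_i|+2w\leq\tfrac12\D|S_i|+2w.
\]
Let $T=S_F$. By \eqref{sizeS} we have $\D|T|\leq2^{-F}\cdot8wK+4w\leq12w$.

Suppose that a long step from $u$ is not useful. At that moment every vertex within $F$ arcs of $u$ has load at least $\l+\D$. So each such vertex lies in $S$ and has more than $\D$ arcs leaving it. By induction on $i$, every vertex within $F-i$ arcs of $u$ lies in $S_i$. Thus $u\in T$.
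\claimend

Let $N$ be the number of steps in the run. Let $N_1$ count the long steps, $N_2$ the steps starting outside $T$, and $N_3$ the short steps starting in $T$, so that $N\leq N_1+N_2+N_3$. At each vertex one step in every $8F$ is long. From \eqref{useful}, \eqref{sizeS} and Claim \ref{cl:core} we obtain
\begin{equation}\label{N12}
N_1\leq\frac{N}{8F}+|S|\leq\frac N{8F}+2wK,\qquad N_2\leq8F(4wK+|S|)=O(FKw).
\end{equation}

\begin{claim}\label{cl:short}
$N_3\leq N/4+O(FKw)$.
\end{claim}
\claimstart
At the start of the run $T$ spans at most $\a|T|\leq3w$ edges. Insert these into an empty graph, and then apply those updates of the run that have both ends in $T$. By Claim \ref{cl:amort} this sequence has \emph{reference} orientations with out-degrees at most $C\a=\D/4$ and $O(Fw)$ reversals in total. Say that $u\in T$ \emph{owns} an edge at a given time if the reference directs it out of $u$. An edge with an end outside $T$ has no owner.

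Let $N_4$ be the number of short steps that start at a vertex of $T$ and use an edge it owns. Cut the short steps from $u\in T$ into blocks of $\D$, the last possibly shorter. By \eqref{distinct} the steps of a block use distinct edges. At most $\D/4$ of these edges are owned by $u$ when the block begins. Any other edge counted in $N_4$ comes to be owned by $u$ during the block, through an insertion or a reversal of the reference. Therefore
\begin{equation}\label{N4}
N_4\leq\frac\D4\left(\frac{N_3}{\D}+|T|\right)+O(Fw)=\frac{N_3}4+O(Fw).
\end{equation}

Let $\Phi$ be the number of tokens held by a vertex of $T$ that does not own their edge. Initially $\Phi\leq\l|T|+3wK=O(Kw)$. An insertion or a reversal of the reference increases $\Phi$ by at most $K$, and a deletion does not increase it. A single pass increases it by at most one. Each of the other $N_3-N_4$ short steps from $T$ lowers $\Phi$ by one, since its recipient either owns the edge or lies outside $T$. As $\Phi\geq0$ at the end of the run,
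\[
N_3-N_4\leq N_4+FN_1+N_2+O(FKw).
\]
By \eqref{N12} and \eqref{N4} this gives $N_3/2\leq N/8+O(FKw)$.
\claimend

Combining Claim \ref{cl:short} with \eqref{N12}, we get $N\leq N/8+N/4+O(FKw)$, and so $N=O(FKw)$. The number of passes is at most $N+FN_1=O(FKw)$. This is the required contradiction, and Theorem \ref{th3} is proved.
\proofend

\section{Final Remarks}
Our worst-case bounds count moves. They do not bound the time needed to find the moves by $O(\log\log n)$. We have also not shown that $\log\log n$ moves are necessary, except for the algorithms covered by Remark \ref{rem:lower}.

Randomness enters Theorem \ref{th3} only through the counters in Claim \ref{cl:smooth}, and it would be interesting to have a deterministic version. Two other problems remain: to remove the term $\log D$ from Theorem \ref{th2}, and to obtain a load close to one for the unrestricted update sequences of Theorem \ref{th3}.

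\end{document}
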